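\documentclass{article}

\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\k}{\mathbf k}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathcal N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\Sym}{\mathfrak S}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\ent}[1]{\left\lfloor #1 \right\rfloor}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\begin{document}

\title{The largest finite groups of polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
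\maketitle

\begin{abstract}
We determine the maximal order of a finite group of polynomial automorphisms in large dimension. Let $\k$ be a number
field containing exactly $w$ roots of unity. For $n$ large, a finite subgroup of $\Aut(\A^n_\k)$ has at most $w^n\,n!$
elements, and up to isomorphism only the monomial group reaches this bound. For linear groups over $\Q$ this is a
theorem of Feit and Friedland. The bound holds on every smooth acyclic variety, and a group that comes close to it has a
rational fixed point. The proof compares Sylow subgroups for different primes, by counting points of their fixed loci
over finite fields and decomposing the normal bundles of these loci.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Feit's bound for polynomial automorphisms}

\paragraph{Linear groups.--}
There are two classical questions on the orders of the finite subgroups of $\GL_n(\Q)$. One asks for their least common
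multiple. It is a question about $p$-groups, and Minkowski answered it in 1887 (see \cite{Serre07}). The other asks for
their maximum. It involves all primes at once, and its solution came a century later, after the classification of finite
simple groups.

\begin{thm}[Feit \cite{Feit}, Friedland \cite{Friedland}]\label{ThmFeit}
For $n$ large enough, every finite subgroup of $\GL_n(\Q)$ has order at most $2^n\,n!$. Equality holds only for the
conjugates of the group of signed permutation matrices.
\end{thm}

Both authors rely on Weisfeiler's estimates for Jordan's theorem \cite{Weisfeiler}, which Collins later made optimal
\cite{Collins}. We refer to \cite{GL} for the history and for the exceptions in small dimension.

\paragraph{Polynomial automorphisms.--}
The same questions make sense for the group $\Aut(\A^n_\k)$ of polynomial automorphisms over a number field $\k$. Abboud
\cite{Abboud} treated $p$-groups: a finite $p$-subgroup of $\Aut(\A^n_\k)$ is isomorphic to a subgroup of $\GL_n(\k)$ if
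$p$ is odd, and of $\GL_n(\k(\sqrt{-1}))$ if $p=2$. Taking the product over all primes bounds the order of any finite
subgroup, and to our knowledge this is the best bound available so far. Over $\Q$ it is of size
$(4.82\ldots+o(1))^n\,n!$. Even the product of Minkowski's optimal bounds is of size $(3.41\ldots+o(1))^n\,n!$ (see
\cite{GL}), so an argument that treats one prime at a time cannot reach $2^n\,n!$.

We solve the second question in large dimension. Write $\mu(\k)$ for the group of roots of unity in $\k$. The monomial
matrices with nonzero entries in $\mu(\k)$ form the wreath product $\mu(\k)\wr\Sym_n$.

\begin{bigtheorem}\label{ThmMain}
Let $\k$ be a number field, or more generally a finitely generated extension of $\Q$, and let $w=|\mu(\k)|$. There is
an integer $n_0(\k)$ such that, for $n\geq n_0(\k)$, every finite subgroup $G$ of $\Aut(\A^n_\k)$ satisfies
\[ |G|\leq w^n\,n!. \]
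This bound is attained, and equality holds if and only if $G\simeq\mu(\k)\wr\Sym_n$.
\end{bigtheorem}

The proof of Theorem \ref{ThmFeit} starts from an $n$-dimensional representation of the whole group, and here we are not
given one. Finite groups of polynomial automorphisms need not be linearizable (see \cite{FMJ}). Each Sylow subgroup has
a fixed point, and hence a tangent representation, but the fixed point depends on the subgroup.

\paragraph{Acyclic varieties.--}
Fix an embedding $\k\subset\C$. In this article, \emph{varieties} are smooth and geometrically connected. A variety $X$
over $\k$ is \emph{acyclic} (resp.\ \emph{$\Q$-acyclic}) if $X(\C)$ has the integral (resp.\ rational) homology of a
point. Theorem \ref{ThmMain} is a consequence of the following fixed point theorem.

\begin{bigtheorem}\label{ThmFixed}
Let $\k$ and $w$ be as above. There are constants $C$ and $n_1$, depending only on $\k$, with the following property.
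Let $X$ be an acyclic variety over $\k$ of dimension $n\geq n_1$, and let $G\subset\Aut_\k(X)$ be a finite group with
\[ |G|>C\,w^n\,(n-1)!. \]
Then $G$ has a unique fixed point $x$, this point is $\k$-rational, and in a suitable basis of $T_xX$ the tangent
representation embeds $G$ into $\mu(\k)\wr\Sym_n$.
\end{bigtheorem}

\begin{rmq}
Our proof uses the classification of finite simple groups, but it does not use Theorem \ref{ThmFeit}. We do not compute
$n_0(\k)$, and we say nothing about small dimensions. In the case of equality we identify the group and its tangent
representation; conjugacy inside $\Aut(\A^n_\k)$ is not addressed.
\end{rmq}

\paragraph{Other nonlinear groups.--}
Finite groups of birational transformations of a given variety over a finitely generated field of characteristic zero
have bounded order, by work of Prokhorov and Shramov \cite{PS} and of Birkar \cite{Birkar}. Mundet i Riera
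\cite{Mundet} proved Jordan's theorem for diffeomorphism groups of acyclic manifolds. These theorems apply to larger
groups than ours, but they do not give optimal constants.

\subsection{Composition factors of large groups}

The main step is to show that a group whose order is within an exponential factor of $n!$ owes most of its size to
alternating groups. We denote by $\Alt_m$ the alternating group of degree $m$.

\begin{bigtheorem}\label{ThmAlt}
Let $\k$ be a finitely generated extension of $\Q$, and let $c,\varepsilon\in(0,1]$. There is $\eta\in(0,1)$ such that
the following holds for $n$ large enough. Let $X$ be an acyclic variety of dimension $n$ over $\k$, and let
$G\subset\Aut_\k(X)$ be a finite group with $|G|\geq c^n\,n!$. If $\Alt_{m_1},\dots,\Alt_{m_t}$ are the alternating
composition factors of $G$ of degree at least $\eta n$, listed with multiplicity, then
\[ m_1+\cdots+m_t\geq(1-\varepsilon)\,n. \]
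\end{bigtheorem}

The method is as follows. The fixed locus of a $q$-subgroup $Q\subset G$ is $\Q$-acyclic. Reduction to a finite field,
as in \cite{Serre07, Serre09, Abboud}, shows that Minkowski's bound holds on this locus for \emph{every} prime. We then
attach to $Q$ an integer $\delta(Q)$, which measures how far its action on the normal bundle is from being diagonal over
$\k$. The key inequality (Proposition \ref{PropKey}) is
\[ (p-1)\,v_p(|N_G(Q)|)\leq n-\delta(Q) \]
for most large primes $p$. It says that two primes compete for the same $n$ dimensions as soon as a $p$-subgroup
normalizes a $q$-subgroup. Large alternating factors turn out to be the only way to avoid this competition. The idea of
studying a finite group through its subgroups of order $p^aq^b$ also appears, for Jordan's theorem, in the work of Mundet
i Riera and Turull \cite{MT}.

Section \ref{SecNormalizers} proves the key inequality, Section \ref{SecAlternating} proves Theorem \ref{ThmAlt}, and
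Section \ref{SecMain} proves Theorems \ref{ThmMain} and \ref{ThmFixed}.

\section{Finite $q$-groups and their normalizers}\label{SecNormalizers}

\subsection{Preliminaries}

\paragraph{Notation.--}
From now on $\k\subset\C$ is finitely generated over $\Q$, $X$ is an acyclic variety of dimension $n$ over $\k$, and $G$
is a finite subgroup of $\Aut_\k(X)$. The phrase ``$n$ large'' and the symbols $O$, $o$, $\ll$ may depend on $\k$ and on
constants fixed beforehand, but never on $X$ or $G$.

The letters $p,q$ denote primes, and $v_p$ is the $p$-adic valuation. For a finite group $H$ we set
\[ s_p(H)=(p-1)\,v_p(|H|). \]
Let $\k_0=\k\cap\overline\Q$; this is a number field. Let $\Sigma$ be the finite set consisting of $2$ and the primes
that ramify in $\k_0$. It contains every prime factor of $w$.

\paragraph{Fixed points.--}
Suppose that a finite group acts faithfully on a variety, over a field in which its order is invertible. Then the fixed
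locus is smooth. At a fixed point, the group acts faithfully on the normal space to this locus, without nonzero invariant
vectors. We also use Smith's theorem: if a finite $q$-group acts smoothly on a manifold with the $\F_q$-homology of a
point, then its fixed set has the $\F_q$-homology of a point (see \cite[Chapter III]{Bredon}).

\subsection{Minkowski's bound for $\Q$-acyclic varieties}

For an integer $d\geq0$, set
\[
M(d,q)=\sum_{j\geq0}\ent{\frac{d}{q^j(q-1)}}\quad\text{if }q\notin\Sigma,
\qquad\qquad M(d,q)=c_0\,d\quad\text{if }q\in\Sigma,
\]
where $c_0=c_0(\k)$ is a positive integer, large enough for the next proposition.

\begin{prop}\label{PropMinkowski}
A finite $q$-group $Q$ satisfies $v_q(|Q|)\leq M(d,q)$ in each of the following cases:
\begin{enumerate}
\item $Q$ has a faithful complex character of degree $d$ with values in $\k$;
\item $Q$ acts faithfully by $\k$-automorphisms on a $\Q$-acyclic variety $Y$ of dimension $d$.
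\end{enumerate}
\end{prop}

\begin{proof}
The first case is Schur's theorem for the number field $\k_0$ (see \cite[\S2]{Serre07}). For the second, we follow the
argument given for affine space in \cite[\S2]{Abboud}.

Spread out $Y$ and the action over a normal finitely generated subring $\Lambda\subset\k$ that has fraction field $\k$
and contains $1/q$. By Poincar\'e duality, the compactly supported $\Q_q$-cohomology of $Y_{\overline\k}$ is
$\Q_q(-d)$, placed in degree $2d$. After shrinking $\Spec\Lambda$, all fibers are varieties with this cohomology, and
$Q$ acts faithfully on each of them. If $F$ is the residue field of a maximal ideal, the trace formula shows that the
fiber has exactly $|F|^d$ points over $F$. This number is prime to $q$, so $Q$ fixes one of these points. The tangent
representation then embeds $Q$ into $\GL_d(F)$, and
\[ v_q(|Q|)\leq\sum_{i=1}^d v_q(|F|^i-1). \]
By \cite[\S6, Theorem 7]{Serre07}, we can choose $F$ such that $|F|$ is arbitrarily close in $\Z_q^\times$ to any given
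element $u$ of the image of the $q$-adic cyclotomic character of $\k$. If $q\notin\Sigma$, this image is $\Z_q^\times$.
We take for $u$ a topological generator, and the sum equals $M(d,q)$. If $q\in\Sigma$, the image is open, so it contains
$u=1+q^a$ for some $a\geq2$. The sum is then $ad+v_q(d!)\leq(a+1)d$.
\end{proof}

Set $M(d)=\prod_q q^{M(d,q)}$. For $q\notin\Sigma$ we have $M(d,q)\leq dq/(q-1)^2$, and $M(d,q)=0$ when $q>d+1$.
Mertens' estimate $\sum_{q\leq x}(\log q)/q=\log x+O(1)$ gives a constant $C_1=C_1(\k)\geq1$ such that
\begin{equation}\label{EqM}
M(d)\leq C_1^{\,d}\,d!\qquad\text{for all }d\geq0.
\end{equation}
The order of a finite group acting faithfully on a $\Q$-acyclic variety of dimension $d$ divides $M(d)$. In particular,
$|G|$ divides $M(n)$.

\subsection{The normal character}

Let $Q\subset G$ be a $q$-group and let $Y=X^Q$ be its fixed locus. By Smith's theorem, $Y(\C)$ has the $\F_q$-homology
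of a point. Its integral homology is finitely generated, so $Y$ is a $\Q$-acyclic variety over $\k$. Let $\N$ be the
normal bundle of $Y$ in $X$, and let $\nu(Q)$ be its rank.

The trace of an element of $Q$ on the fibers of $\N$ is a regular function on $Y$ with finitely many values. It is
therefore a constant of $\k$. We obtain a faithful character $\psi_Q$ of $Q$, with values in $\k$ and without trivial
constituent. Write
\[ \psi_Q=e_1\theta_1+\cdots+e_\kappa\theta_\kappa,\qquad e_i\geq1, \]
where the $\theta_i$ are distinct and each is the sum of an orbit of irreducible characters under
$\mathrm{Gal}(\overline\k/\k)$. The corresponding decomposition $\N=\N_1\oplus\cdots\oplus\N_\kappa$ is defined over
$\k$. The normalizer $N_G(Q)$ acts on $Y$ and on $\N$. It permutes the $\theta_i$ and the $\N_i$, preserving the degrees
$\theta_i(1)$ and the multiplicities $e_i$.

\begin{dfn}
We write $\kappa(Q)=\kappa$. The \emph{defect} of $Q$ is
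\[ \delta(Q)=\sum_i e_i\,(\theta_i(1)-1)=n-\dim Y-\sum_i e_i. \]
\end{dfn}

Suppose that $q\notin\Sigma$. The field of values of a nontrivial irreducible character $\chi$ of $Q$ contains a
primitive $q$-th root of unity, as one sees on a central element of order $q$ of $Q/\ker\chi$. Hence
$\theta_i(1)\geq q-1$ for all $i$, and
\begin{equation}\label{EqNu}
\nu(Q)\leq\frac{q-1}{q-2}\,\delta(Q)\qquad(q\notin\Sigma).
\end{equation}

\begin{lemma}\label{LemSize}
There is a constant $C_2=C_2(\k)\geq1$ with the following property. Let $D\geq0$ be an integer and let $b\geq0$. If $R$
is a subgroup of $G$ whose Sylow subgroups $Q$ all satisfy $\delta(Q)\leq D$ and $\kappa(Q)\leq b$, then
\[ |R|\leq w^b\,C_2^{\,D}\,D!. \]
\end{lemma}

\begin{proof}
Let $Q$ be a nontrivial Sylow $q$-subgroup of $R$.

Suppose that $q\in\Sigma$. Each $\theta_i$ of degree $1$ is a homomorphism from $Q$ to $\mu(\k)$. The sum of the other
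$\theta_i$ is a character of degree at most $2D$ with values in $\k$. Since $\psi_Q$ is faithful, Proposition
\ref{PropMinkowski} gives $v_q(|Q|)\leq b\,v_q(w)+2c_0D$.

Suppose that $q\notin\Sigma$. Then $q-2\leq\delta(Q)\leq D$, and Proposition \ref{PropMinkowski} and \eqref{EqNu} give
\[ v_q(|Q|)\leq\frac{q\,\nu(Q)}{(q-1)^2}\leq\frac{qD}{(q-1)(q-2)}. \]
We multiply these bounds by $\log q$ and sum over $q$. By Mertens' estimate,
$\log|R|\leq b\log w+D\log(D+2)+O(D)$.
\end{proof}

\subsection{Normalizers}

\begin{dfn}
A prime $p$ is \emph{admissible for $q$} if
\begin{enumerate}
\item $p\notin\Sigma$, $p\neq q$ and $p(p-1)>n$;
\item $p$ divides neither $q-1$ nor any $q^i-1$ with $i\geq1$ and $q^i\leq n^2$.
\end{enumerate}
\end{dfn}

The first condition implies that $M(d,p)=\ent{d/(p-1)}$ for $d\leq n$. For $n$ large, every prime factor $q$ of $|G|$ is
at most $n+1$. The second condition then involves $O(\log n)$ integers, each at most $n^2$. Consequently,
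\begin{equation}\label{EqAdmissible}
\text{if $q$ divides $|G|$, all but $O(\log n)$ primes $p>2\sqrt n$ are admissible for $q$.}
\end{equation}

The next lemma is a weak form of known results on solvable linear groups (compare \cite{Winter}). Its proof uses a
standard fact: an automorphism of a $q$-group $Q$, of order prime to $q$, is trivial if it is trivial on a normal
subgroup and on the corresponding quotient.

\begin{lemma}\label{LemCoprime}
Let $p$ be admissible for $q$. Let $\chi$ be an irreducible character of degree at most $n$ of a finite $q$-group $Q$.
If an automorphism $g$ of $Q$ of $p$-power order fixes $\chi$, then $g$ acts trivially on $Q/\ker\chi$.
\end{lemma}

\begin{proof}
We argue by induction on $\chi(1)$, and we may assume that $\chi$ is faithful. The center $Z$ of $Q$ is cyclic and acts
by scalars, so $g$ fixes it pointwise. We may thus assume that $Q\neq Z$.

Let $B/Z$ be the group of central elements of $Q/Z$ of order dividing $q$. Every $x\in B\setminus Z$ is conjugate to
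$xz$ for some $z\in Z\setminus\{1\}$, so $\chi(x)=0$. Therefore
\[ 1\leq\langle\chi_{|B},\chi_{|B}\rangle=\chi(1)^2/|B/Z|, \]
and $B/Z$ is an $\F_q$-vector space with at most $n^2$ elements. By admissibility, $p$ does not divide $|\GL(B/Z)|$. So
$g$ is trivial on $B/Z$, and hence on $B$.

Pick $x\in B\setminus Z$. The map $y\mapsto[y,x]$ is a $g$-invariant homomorphism from $Q$ onto the subgroup of order
$q$ of $Z$. Its kernel $Q_1$ is stable under $g$, and $g$ is trivial on $Q/Q_1$. The element $x$ is central in $Q_1$ and
does not act as a scalar. By Clifford's theorem, $\chi_{|Q_1}$ is a sum of $q$ irreducible characters, which are
distinguished by the scalar through which $x$ acts. Since $g$ fixes $x$ and $\chi$, it fixes each of them. By induction
$g$ is trivial on $Q_1$, and hence on $Q$.
\end{proof}

\begin{prop}\label{PropKey}
Let $Q\subset G$ be a $q$-group and let $p$ be admissible for $q$.
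\begin{enumerate}
\item An element of $N_G(Q)$ of $p$-power order that fixes every $\theta_i$ centralizes $Q$.
\item $s_p(N_G(Q))\leq n-\delta(Q)$.
\item $s_p(C_G(Q))\leq n-\kappa(Q)+\dfrac{n}{p-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\k'$ be the field generated over $\k$ by the $|Q|$-th roots of unity. The group $\mathrm{Gal}(\k'/\k)$ is abelian
of order prime to $p$, and it permutes the irreducible constituents of $\theta_i$ transitively. A permutation that
commutes with a transitive abelian group belongs to that group. So an element of $p$-power order that fixes $\theta_i$
fixes each of its constituents. Assertion 1 now follows from Lemma \ref{LemCoprime}, because $\psi_Q$ is faithful.

Let $P$ be a $p$-subgroup of $N_G(Q)$. Let $P_0$ be the kernel of its action on $Y=X^Q$, and let $P_1\subset P_0$ be the
subgroup that fixes every $\theta_i$. Call an index $i$ \emph{heavy} if $e_i\geq p-1$, and \emph{light} otherwise.

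\smallskip
{\sl Step 1. The group $P/P_0$.--} It acts faithfully on the $\Q$-acyclic variety $Y$. By Proposition
\ref{PropMinkowski},
\[ s_p(P/P_0)\leq\dim Y. \]

\smallskip
{\sl Step 2. The group $P_0/P_1$.--} Since $\kappa(Q)\leq n<p^2$, the orbits of $P_0$ on the $\theta_i$ have length $1$
or $p$. If $u$ of them have length $p$, then $|P_0/P_1|\leq p^u$. An index $i$ in such an orbit satisfies
$pe_i\leq n<p(p-1)$, so it is light. Hence
\[ s_p(P_0/P_1)\leq(p-1)u\leq\sum_{i\text{ light}}e_i. \]

\smallskip
{\sl Step 3. The group $P_1$.--} It acts faithfully on each fiber of $\N$, and it commutes with $Q$ by Assertion 1. Over
$\k'$, the bundle $\N_i$ is the sum of the isotypic subbundles $\N_\chi$, where $\chi$ runs over the constituents of
$\theta_i$. At a complex point of $Y$, the fiber of $\N_\chi$ is $W_\chi\otimes U_\chi$. Here $W_\chi$ is the
representation of $Q$ with character $\chi$, and $U_\chi$ is a representation of $P_1$ of dimension $e_i$.

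The trace of $g\in P_1$ on $\N_\chi$ is a regular function on $Y_{\k'}$ with finitely many values, so it is a constant
of $\k'$. Thus the trace of $g$ on $U_\chi$ lies in $\k'$. It also lies in a cyclotomic field of $p$-power conductor,
which is totally ramified at $p$. As $p$ is unramified in $\k'\cap\overline\Q$, this trace is rational. The group
$\mathrm{Gal}(\k'/\k)$ permutes the $\N_\chi\subset\N_i$ transitively and $g$ is defined over $\k$, so the character of
$U_\chi$ depends only on $i$.

It follows that the image of $P_1$ in $\Aut(\N_i)$ has a faithful rational character of degree $e_i$. By Proposition
\ref{PropMinkowski}, its order is at most $p^{\ent{e_i/(p-1)}}$. Hence
\[ s_p(P_1)\leq\sum_{i\text{ heavy}}e_i. \]

\smallskip
{\sl Step 4. Conclusion.--} The three bounds add up to $s_p(P)\leq\dim Y+\sum_ie_i=n-\delta(Q)$, which is Assertion 2.
If $P$ centralizes $Q$, then $P_0=P_1$, so $s_p(P)$ is at most $n$ minus the number of light indices. There are at most
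$n/(p-1)$ heavy indices, and Assertion 3 follows.
\end{proof}

\section{Alternating composition factors}\label{SecAlternating}

\paragraph{Strategy.--}
To apply Proposition \ref{PropKey}, we need a $q$-subgroup whose normalizer contains a large $p$-subgroup. Such a
subgroup can be found when no composition factor has order divisible by $pq$. We first show that groups of Lie type have
too few large prime divisors to be an obstacle. We then remove the large alternating factors by passing to a normal
subgroup.

\subsection{Two lemmas on finite groups}

The first lemma goes back to \v Cunihin (see \cite{Hall}).

\begin{lemma}\label{LemHall}
Let $p\neq q$, and let $R$ be a finite group with no composition factor of order divisible by $pq$. Then $R$ has a
subgroup of order $p^{v_p(|R|)}q^{v_q(|R|)}$.
\end{lemma}

\begin{proof}
Let $V$ be a minimal normal subgroup of $R$. By induction, $R/V$ has such a subgroup $H/V$. By symmetry, we may assume
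that $q$ does not divide $|V|$. Let $P$ be a Sylow $p$-subgroup of $V$. The Frattini argument gives $H=V\,N_H(P)$. So
$N_V(P)/P$ is a normal subgroup of $N_H(P)/P$, of order prime to $pq$, with quotient $H/V$. By the Schur--Zassenhaus
theorem it has a complement. The preimage of this complement in $N_H(P)$ has the required order.
\end{proof}

The second lemma relies on the following theorem.

\begin{thm}[Erd\H os--Murty, \cite{EM}]\label{ThmEM}
Let $r\geq2$ be an integer and let $\epsilon(p)$ be a function that tends to $0$. For all but $o(x/\log x)$ primes
$p\leq x$, the multiplicative order of $r$ modulo $p$ is at least $p^{1/2+\epsilon(p)}$.
\end{thm}

\begin{lemma}\label{LemLie}
Fix $\eta\in(0,1)$. Let $S$ be a finite simple group of Lie type whose order divides $M(n)$. Then $|S|$ has
$o(n/\log n)$ prime divisors in the interval $(\eta n,n]$, uniformly in $S$.
\end{lemma}

\begin{proof}
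Let $r$ be the characteristic of $S$, let $r^f$ be its field parameter, and let $l$ be the rank of the ambient algebraic
group. We use the conventions $\mathrm{PSU}_{l+1}(r^f)$, ${}^2B_2(2^f)$, and so on. Write $\Phi_j$ for the $j$-th
cyclotomic polynomial. The order formulas \cite[\S9.4 and \S14.3]{Carter} give:
\begin{itemize}
\item[(a)] $v_r(|S|)\geq fl^2/2$ and $|S|\leq r^{3v_r(|S|)}$;
\item[(b)] every prime divisor $p\neq r$ of $|S|$ divides $r^{fi}-1$ for some $1\leq i\leq4l$;
\item[(c)] there are integers $j\in[l,4l]$ and $z\in[1,l+1]$ such that $\Phi_j(r^f)$ divides $z\,|S|$.
\end{itemize}

Let $\epsilon>0$. If $r\notin\Sigma$, then (a) gives $\log|S|\leq6n(\log r)/(r-1)$. For $r$ larger than some
$r_0(\epsilon)$ this is at most $\epsilon n$, and $|S|$ has at most $\epsilon n/\log(\eta n)$ prime divisors larger than
$\eta n$. It is therefore enough to prove the lemma when $r$ is fixed.

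Take $j$ as in (c) and set $h=fj$. By (a), $h\ll n$. We claim that
\begin{equation}\label{EqH}
h\ll\sqrt n\,(\log n)^{3/2}.
\end{equation}
We may assume that $h>\max\Sigma$. The integer $\Phi_h(r)$ divides $\Phi_j(r^f)$, and hence divides $z\,M(n)$. Its prime
factors are congruent to $1$ modulo $h$, except possibly for the largest prime factor of $h$, which occurs at most once.
Hence
\[
\log\Phi_h(r)\leq\log(hz)+\sum_{\substack{p\leq n+1\\ p\equiv1\bmod h}}\frac{2n\log p}{p-1}
\ll\log n+\frac{n(\log n)^2}{h}.
\]
On the other hand, $\Phi_h(r)\geq r^{\varphi(h)}\prod_{i\geq1}(1-2^{-i})\geq2^{\varphi(h)-2}$, and
$\varphi(h)\gg h/\log n$. This proves \eqref{EqH}.

Now let $p\in(\eta n,n]$ divide $|S|$, with $n$ large. By (b) and \eqref{EqH}, the order of $r$ modulo $p$ is at most
$4fl\leq4h<p^{1/2}(\log p)^2$. By Theorem \ref{ThmEM}, there are $o(n/\log n)$ such primes.
\end{proof}

\subsection{Removing the large alternating factors}\label{SubsecRemove}

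Fix $\eta\in(0,1)$. Let $\Alt_{m_1},\dots,\Alt_{m_t}$ be the alternating composition factors of $G$ of degree at least
$\eta n$, with multiplicity. Set
\[ a=m_1+\cdots+m_t,\qquad\Delta=\lceil9\sqrt n/\eta\rceil,\qquad D=n-a+\Delta. \]
We say that a prime is \emph{auxiliary} if it lies in $(2\sqrt n,4\sqrt n]$. By \eqref{EqAdmissible}, if $n$ is large,
then for every prime factor $q$ of $|G|$ there is an auxiliary prime that is admissible for $q$.

\begin{lemma}\label{LemRemove}
For $n$ large, the following assertions hold.
\begin{enumerate}
\item We have $t\leq2/\eta$ and $D\geq0$. Every auxiliary prime $p$ satisfies $\sum_is_p(\Alt_{m_i})\geq a-\Delta$.
\item There is a normal subgroup $R$ of $G$, with no alternating composition factor of degree at least $\eta n$, such
that $|G/R|$ divides $t!\,\prod_im_i!$.
\item We have $|G|\leq t!\,w^n\,C_2^{\,D}\,D!\,\prod_im_i!$.
\end{enumerate}
\end{lemma}

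\begin{proof}
Let $p$ be an auxiliary prime. We have $s_p(\Alt_m)\geq(p-1)\ent{m/p}\geq m-m/p-p$, and therefore
\[ n\geq s_p(G)\geq\sum_is_p(\Alt_{m_i})\geq a-\frac ap-tp. \]
Since $t\leq a/(\eta n)$, the right-hand side is at least $a/2$ for $n$ large. Thus $a\leq2n$ and $t\leq2/\eta$, so
$a/p+tp\leq\Delta$. This proves Assertion 1.

Fix a chief series of $G$, and consider the chief factors $U/V$ that are powers of some $\Alt_m$ with $m\geq\eta n$. Let
$R$ be the intersection of their centralizers. For $m\geq7$ we have $\Aut(\Alt_m^{\,j})=\Sym_m\wr\Sym_j$, so $|G/R|$
divides $t!\,\prod_im_i!$. The image of $R\cap U$ in such a factor $U/V$ is central, hence trivial. So the composition
factors of $R$ all come from the other chief factors. This proves Assertion 2, and shows that all the $\Alt_{m_i}$ occur
in $G/R$.

Let $Q$ be a nontrivial Sylow $q$-subgroup of $R$, and let $p$ be an auxiliary prime that is admissible for $q$. The
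Frattini argument gives $G=R\,N_G(Q)$, so $s_p(N_G(Q))\geq s_p(G/R)\geq a-\Delta$. By Proposition \ref{PropKey},
$\delta(Q)\leq D$. Since $\kappa(Q)\leq n$, Lemma \ref{LemSize} gives $|R|\leq w^nC_2^{\,D}D!$, and Assertion 3 follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThmAlt}}

Set $\rho=\varepsilon/6$. We consider the primes in the interval $I=(\eta n,\rho n]$, where $\eta<\rho$ is chosen below.
Such a prime $p$ is called \emph{full} if $s_p(G)\geq(1-2\rho)n$.

\smallskip
{\sl Step 1. There are many full primes.--}
By \eqref{EqM} and the hypothesis on $|G|$,
\[ \sum_p\bigl(M(n,p)-v_p(|G|)\bigr)\log p=\log\frac{M(n)}{|G|}\leq n\log(C_1/c), \]
and every term of the sum is nonnegative. If $p\in I$ is not full and $n$ is large, then
\[ M(n,p)-v_p(|G|)\geq\frac{2\rho n}{p-1}-1\geq\frac{\rho n}{p}. \]
So the sum of $(\log p)/p$ over the primes of $I$ that are not full is at most $\rho^{-1}\log(C_1/c)$. By Mertens'
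estimate, the sum over all primes of $I$ is $\log(\rho/\eta)$ up to an absolute constant. We fix $\eta$ so small that the
sum over the full primes is at least $1$. Each of its terms is at most $(\log n)/(\eta n)$, so there are at least
$\eta n/\log n$ full primes.

\smallskip
{\sl Step 2. Choice of two full primes.--}
Let $R$ be the subgroup given by Lemma \ref{LemRemove} for this $\eta$. Set $B=2/\eta$, so that $v_p(|G|)\leq B$ for
every $p\in I$. Fix a full prime $q$. We discard the primes $p\in I$ of the following three kinds.
\begin{itemize}
\item The primes that are not admissible for $q$. There are $O(\log n)$ of them, by \eqref{EqAdmissible}.
\item The primes such that $p^j\equiv1\bmod q$ for some $1\leq j\leq B$. They lie in at most $B^2$ classes modulo $q$.
Since $q>\eta n$, there are $O(1)$ of them.
\item The primes $p\neq q$ such that $pq$ divides the order of a composition factor of $R$. At most $B$ composition
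factors of $R$ have order divisible by $q$. None of them is alternating, because $q>\eta n$, and none is sporadic or
the Tits group if $n$ is large. By the classification, they are cyclic or of Lie type. By Lemma \ref{LemLie}, there are
$o(n/\log n)$ primes of this kind.
\end{itemize}
For $n$ large, some full prime $p$ has not been discarded.

\smallskip
{\sl Step 3. The $q$-part of $R$ is small.--}
By Lemma \ref{LemHall}, $R$ has a subgroup $H$ of order $p^{v_p(|R|)}q^{v_q(|R|)}$. The number of Sylow $q$-subgroups of
$H$ is a power $p^j$ with $j\leq B$, and it is congruent to $1$ modulo $q$. By the choice of $p$, it equals $1$. So $R$
has a Sylow $q$-subgroup $Q$ that is normalized by $H$. By the Frattini argument, $[G:N_G(Q)]=[R:N_R(Q)]$, and this index
is prime to $p$. Proposition \ref{PropKey} gives
\[ (1-2\rho)n\leq s_p(G)=s_p(N_G(Q))\leq n-\delta(Q). \]
From Proposition \ref{PropMinkowski} and \eqref{EqNu}, we deduce that $s_q(R)\leq\nu(Q)\leq2\delta(Q)\leq4\rho n$.

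Finally, $q>t$ and $(q-1)v_q(m!)\leq m$ for every $m$, so $s_q(G/R)\leq a$ by Lemma \ref{LemRemove}. As $q$ is full,
\[ a\geq s_q(G)-s_q(R)\geq(1-6\rho)n=(1-\varepsilon)n. \]
This proves Theorem \ref{ThmAlt}. \qed

\section{Groups of almost maximal order}\label{SecMain}

Fix a real number $\beta>0$, depending only on $\k$, such that
\begin{equation}\label{EqBeta}
\beta\leq\frac1{3C_1},\qquad(c_0+2)\,\beta<1,\qquad(wC_2)^\beta\leq\frac32.
\end{equation}
We prove Theorem \ref{ThmFixed} with $C=C_1$. Until the end of its proof, we assume that $n$ is large and that
\begin{equation}\label{EqBig}
|G|>C_1\,w^n\,(n-1)!.
\end{equation}
Note that $\Delta=O(\sqrt n)$ for every fixed $\eta$, so that $(n+\Delta)!=e^{o(n)}\,n!$.

\subsection{The dominant composition factor}

\begin{prop}\label{PropDominant}
The group $G$ has a composition factor $\Alt_m$ with $m\geq(1-\beta)n$.
\end{prop}

\begin{proof}
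Choose $\varepsilon\in(0,\beta/2]$ such that $C_2^{2\varepsilon}\leq2^{\beta/2}$. Since $w\geq2$, we have $|G|\geq n!$.
Let $\eta$ be given by Theorem \ref{ThmAlt} for $c=1$. With the notation of \S\ref{SubsecRemove}, we get
$D\leq\varepsilon n+\Delta\leq2\varepsilon n$.

Suppose that $m_i<(1-\beta)n$ for all $i$. The numbers $m_1,\dots,m_t,D$ are then all less than $(1-\beta)n$, and their
sum is $n+\Delta$. Some of them add up to an integer $u\in[\beta n,(1-\beta)n]$. Indeed, either one of them is at least
$\beta n$, or we add them one at a time until the sum first reaches $\beta n$, and we use $\beta\leq1/3$. Both $u$ and
$n+\Delta-u$ are at least $\beta n$, so
\[ D!\,\prod_im_i!\leq u!\,(n+\Delta-u)!\leq2^{-\beta n}\,(n+\Delta)!. \]
By Lemma \ref{LemRemove}, $|G|\leq2^{-\beta n/2+o(n)}\,w^n\,n!$. This contradicts \eqref{EqBig}.
\end{proof}

From now on, we use the notation of \S\ref{SubsecRemove} with $\eta=2/3$. Since $a\leq n+\Delta<4n/3$, we have $t=1$. So
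$\Alt_m$ occurs exactly once among the composition factors of $G$, and
\[ D=n-m+\Delta\leq\beta n+\Delta. \]
We shall use several times that each composition factor of a subdirect product is a composition factor of one of the
factors of the product.

\begin{lemma}\label{LemOrbit}
Let $Q\subset G$ be a $q$-group such that $\Alt_m$ is a composition factor of $N_G(Q)/C_G(Q)$. Then $N_G(Q)$ has an orbit
of length $b\geq m$ on the set of the $\theta_i$, and $\theta_i(1)=e_i=1$ for every $\theta_i$ in this orbit.
\end{lemma}

\begin{proof}
Let $H$ be the kernel of the action of $N_G(Q)$ on the $\theta_i$, and let $p$ be an auxiliary prime that is admissible
for $q$. By Assertion 1 of Proposition \ref{PropKey}, $p$ does not divide $|H/C_G(Q)|$. But $p$ divides $|\Alt_m|$. So
$\Alt_m$ is a composition factor of $N_G(Q)/H$, and hence of the group induced on some orbit. The length $b$ of this
orbit satisfies $b!\geq m!/2$, so $b\geq m$. For $\theta_i$ in the orbit we have $b\,e_i\,\theta_i(1)\leq n<2m$, which
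forces $e_i=\theta_i(1)=1$.
\end{proof}

\subsection{A large normal $q$-subgroup}

We recall some facts on the generalized Fitting subgroup (see \cite[\S31]{Aschbacher}). Let $O_q(G)$ be the largest
normal $q$-subgroup of $G$, and let $F=\prod_qO_q(G)$. The \emph{components} of $G$ are its subnormal quasisimple
subgroups. Distinct components commute. They generate a normal subgroup $E$, and $E/Z(E)$ is the direct product of their
simple quotients. The centralizer of $FE$ in $G$ is abelian.

\begin{prop}\label{PropNormal}
There is a prime $q$ such that $\Alt_m$ is a composition factor of $G/C_G(O_q(G))$.
\end{prop}

\begin{proof}
Suppose not. Then $\Alt_m$ is not a composition factor of $G/C_G(F)$. Since $C_G(F)\cap C_G(E)$ is abelian, $\Alt_m$ is a
composition factor of $G/C_G(E)$.

\smallskip
{\sl Case 1. $\Alt_m$ is not a composition factor of $E$.--}
The group $G/C_G(E)$ embeds into $\Aut(E/Z(E))$, and the outer automorphism group of a finite simple group is solvable.
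So $\Alt_m$ is a composition factor of the permutation group that $G$ induces on its components. In particular, there are
at least $m$ components.

Let $Q$ be a Sylow $2$-subgroup of $E$. Since $G=E\,N_G(Q)$, the group $N_G(Q)$ induces the same permutation group on the
components. The group $C_G(Q)$ normalizes every component $L$, because $Q\cap L$ is not central in $L$. So Lemma
\ref{LemOrbit} applies to $Q$. It provides $b\geq m$ homomorphisms $Q\to\mu(\k)$ among the constituents of $\psi_Q$. Let
$Q_0$ be the intersection of their kernels. The quotient $Q/Q_0$ embeds into $\mu(\k)^b$, so it is generated by
$b\leq n$ elements. The other constituents form a faithful character of $Q_0$, with values in $\k$ and of degree at most
$n-b\leq\beta n$. So $|Q_0|\leq2^{c_0\beta n}$, and $Q$ is generated by at most $(1+c_0\beta)n$ elements.

On the other hand, a Sylow $2$-subgroup of a nonabelian simple group is never cyclic. So $Q$ maps onto $(\Z/2\Z)^{2m}$,
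and it needs at least $2(1-\beta)n$ generators. This contradicts \eqref{EqBeta}.

\smallskip
{\sl Case 2. $\Alt_m$ is a composition factor of $E$.--}
There is a unique component $L$ with $L/Z(L)\simeq\Alt_m$, so $L$ is normal in $G$. Its centralizer $R'=C_G(L)$ has index
at most $|\Aut(\Alt_m)|=m!$. Let $Q$ be a nontrivial Sylow $q$-subgroup of $R'$, and let $p$ be an auxiliary prime that
is admissible for $q$. Since $L\subset C_G(Q)$, we have
\[ s_p(N_G(Q))\geq s_p(C_G(Q))\geq m-\Delta=n-D. \]
Proposition \ref{PropKey} gives $\delta(Q)\leq D$ and $\kappa(Q)\leq D+\sqrt n$. By Lemma \ref{LemSize} and
\eqref{EqBeta},
\[ |G|\leq m!\,w^{D+\sqrt n}\,C_2^{\,D}\,D!\leq(n+\Delta)!\,(wC_2)^{\beta n}\,e^{o(n)}\leq(3/2)^n\,e^{o(n)}\,n!. \]
As $w\geq2$, this contradicts \eqref{EqBig}.
\end{proof}

\subsection{Proof of Theorems \ref{ThmMain} and \ref{ThmFixed}}

\begin{proof}[Proof of Theorem \ref{ThmFixed}]
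Let $Q=O_q(G)$ be given by Proposition \ref{PropNormal}. The whole group $G$ acts on $Y=X^Q$ and on its normal bundle.
By Lemma \ref{LemOrbit}, there is a decomposition over $\k$
\[ \N=\mathcal L_1\oplus\cdots\oplus\mathcal L_b\oplus\N',\qquad b\geq m, \]
in which the $\mathcal L_i$ are line bundles that $G$ permutes transitively, and $\N'$ is $G$-stable. Set $j=n-b$, so
that $0\leq j\leq\beta n$.

The total space of $\N'$ is a $\Q$-acyclic variety of dimension $j$. Let $K$ be the kernel of the action of $G$ on it. By
Proposition \ref{PropMinkowski} and \eqref{EqM}, $|G/K|\leq C_1^{\,j}\,j!$. The group $K$ fixes $Y$ pointwise and acts
trivially on $\N'$, so it acts faithfully on $\mathcal L_1\oplus\cdots\oplus\mathcal L_b$. An element of $K$ that
preserves $\mathcal L_i$ acts on it by a unit of finite order of $\mathcal O(Y)$, that is, by an element of $\mu(\k)$.
Hence $|K|\leq w^b\,b!$, and
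\[
|G|\leq w^b\,b!\;C_1^{\,j}\,j!\leq w^n\,n!\cdot C_1^{\,j}\binom nj^{-1}.
\]

Suppose that $j\geq1$. Then $C_1^{\,j}\binom nj^{-1}\leq(C_1j/n)^j$. The function $x\mapsto(C_1x/n)^x$ decreases on
$[1,n/(3C_1)]$, and this interval contains $j$ by \eqref{EqBeta}. We obtain $|G|\leq C_1w^n(n-1)!$, which contradicts
\eqref{EqBig}.

Thus $j=0$, and $Y$ is a variety of dimension zero over $\k$, that is, a rational point $x$. The group $G$ fixes $x$, and
it has no other fixed point because $X^G\subset X^Q$. It acts faithfully on
$T_xX=\mathcal L_1\oplus\cdots\oplus\mathcal L_n$. Choose a nonzero vector $v\in\mathcal L_1$, and elements $g_i\in G$
with $g_i\mathcal L_1=\mathcal L_i$. The stabilizer of $\mathcal L_1$ multiplies $v$ by elements of $\mu(\k)$. So in the
basis $(g_1v,\dots,g_nv)$, the matrices of $G$ belong to $\mu(\k)\wr\Sym_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
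The affine space is acyclic. Suppose that $n\geq n_1$, $n>C$ and $|G|\geq w^n\,n!$. By Theorem \ref{ThmFixed}, $G$ embeds
into $\mu(\k)\wr\Sym_n$, which has order $w^n\,n!$. So the two groups are isomorphic. The bound is attained because
$\mu(\k)\wr\Sym_n\subset\GL_n(\k)\subset\Aut(\A^n_\k)$.
\end{proof}

\subsection{Optimality of the hypotheses}

\paragraph{The dimension.--}
Theorem \ref{ThmMain} fails for some small $n$, already for linear groups: the Weyl group of type $E_8$ is a subgroup of
$\GL_8(\Q)$ of order $696\,729\,600>2^8\,8!$. Moreover, $n_0$ must depend on $\k$, and not only on $w$. The real field
$\k=\Q(\cos(2\pi/N))$ has $w=2$, while $\GL_2(\k)$ contains a dihedral group of order $2N$.

\paragraph{The variety.--}
The bound does not extend from acyclic varieties to all rational affine varieties. The group $\Sym_3\wr\Sym_n$, of order
$6^n\,n!$, acts faithfully on $(\A^1_\Q\setminus\{0,1\})^n$. In particular, Theorem \ref{ThmMain} is false for
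birational transformations of $\A^n_\Q$.

\end{document}
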